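\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newcommand{\Clique}{\mathsf{Clique}}
\newcommand{\DomSet}{\mathsf{DomSet}}
\newcommand{\Hyp}{\mathrm{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\paragraph}[1]{\medskip\noindent{\bf #1}}

\title{From the Clique Hypothesis to Time Lower Bounds for Approximation:\\ Clique, Hyperclique, and More}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How long does it take to find a clique of size $r$ in an $N$-vertex graph that contains a clique of size $q$, when $q$ is arbitrarily larger than $r$? Chalermsook et al.\ proved a lower bound of $N^{\Omega(r)}$ under Gap-ETH, a hypothesis that has since been refuted. A recent note rules out FPT time under the Clique Hypothesis, which says that exact $k$-Clique needs time $n^{\Omega(k)}$.

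We prove that, under the Clique Hypothesis, the task needs time $N^{\Omega(r^{1/4})}$ for every $q\ge r$. In $(2j-1)$-uniform hypergraphs it needs time $N^{\Omega(r^{1-1/j})}$, which approaches the cost of enumeration as $j$ grows. We also weaken the assumption. If exact $k$-Clique needs time $n^{\Omega(k)}$ in $d$-uniform hypergraphs for even one constant $d$, then the task needs time $N^{\Omega(r^{1/(2d)})}$ in ordinary graphs. Hence Maximum Clique has no non-trivial FPT-approximation under this weaker assumption.

The proofs rest on an explicit code whose rate does not depend on the number of shares. We show that, for graphs, its rate is optimal up to a constant factor among all codes of this kind, linear or not. We obtain neither the exponent $\Omega(r)$ for graphs nor hardness under $\mathsf{FPT}\ne\mathsf{W}[1]$.
\end{abstract}

\section{Introduction}

An FPT-approximation algorithm for Maximum Clique ($\Clique$) may spend any amount of time that depends on the optimum, multiplied by a fixed polynomial in the input size. It is \emph{non-trivial} if the clique it returns grows with the optimum, however slowly. The underlying decision problem is the \emph{$(q,r)$-gap problem}: given a graph on $N$ vertices, tell whether it has a clique of size $q$ or has none of size $r$. Trying all sets of $r$ vertices takes time $N^{r+O(1)}$. The question is how much one gains when $q$ is enormous compared with $r$.

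Chalermsook et al.~\cite{CCK17} showed under Gap-ETH that one gains essentially nothing: the time is $N^{\Omega(r)}$ for all $q\ge r$. They called such problems \emph{inherently enumerative}, and proved that Minimum Dominating Set ($\DomSet$) is another one. The subexponential algorithms for 3-SAT~\cite{Ope26,Ant26} refute ETH and therefore Gap-ETH, so these theorems no longer give evidence of hardness.

A natural replacement is the \emph{Clique Hypothesis}, by which exact $k$-Clique on $n$ vertices needs time $n^{\Omega(k)}$. It involves no gap, and it must hold if $\Clique$ is inherently enumerative (take $q=r$). We write $\Hyp_d$ for the same statement about $d$-uniform hypergraphs. Thus $\Hyp_2$ is the Clique Hypothesis, and $\Hyp_d$ implies $\Hyp_{d+1}$.

\paragraph{Our Results and Techniques.}
Our main result is a lower bound whose exponent is polynomial in $r$ and independent of $q$.

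\begin{theorem}\label{thm:graph}
Assume $\Hyp_d$ for some $d\ge2$. There are $\delta,r_0>0$ such that, for all integers $q\ge r\ge r_0$, the $(q,r)$-gap problem on $N$-vertex graphs cannot be solved in time $O_{q,r}(N^{\delta r^{1/(2d)}})$. In particular, $\Clique$ is totally FPT inapproximable. Under the Clique Hypothesis the bound is $N^{\Omega(r^{1/4})}$.
\end{theorem}

For hypergraphs of constant uniformity, the power of $r$ can be brought arbitrarily close to one.

\begin{theorem}\label{thm:hyper}
Assume $\Hyp_d$ for some $d\ge 2$. Let $j\ge2$ and $h=d(j-1)+1$. There are $\delta,r_0>0$ such that, for all integers $q\ge r\ge r_0$, the $(q,r)$-gap problem on $N$-vertex $h$-uniform hypergraphs cannot be solved in time $O_{q,r}(N^{\delta r^{1-1/j}})$.
\end{theorem}

If the clique problem is inherently enumerative in some uniformity $d$, then $\Hyp_d$ holds. Theorem~\ref{thm:hyper} is therefore a converse, at the price of a larger uniformity and an arbitrarily small power of $r$. To complete the picture, we also give a short proof that $\DomSet$ is inherently enumerative under any $\Hyp_d$ (Theorem~\ref{thm:domset}).

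We outline the proof for graphs. We encode an assignment to $k$ variables into $q$ \emph{shares}, each an $O(1/t)$ fraction of its length. The vertices of our graph are the possible shares. Two shares are adjacent if they are consistent and the variables that they jointly reveal violate no constraint. We need every constraint to be examined by some pair among \emph{any} $r$ shares, where $r$ depends on $t$ but not on $q$. Shares that merely list some of the variables cannot achieve this, since a typical variable is missing from most of them.

Our shares store a few variables in the clear, together with the sums over a partition of the variables into small blocks. Shares $a$ and $b$ reveal a variable when $b$ stores all other members of its block in the partition of $a$. We arrange that every variable colors the shares with $t^2$ colors, and that any two shares of the same color reveal it. By the pigeonhole principle, among any $t^{2d}+1$ shares some pair reveals any given $d$ variables. The arrangement requires $k$ to be very large in terms of $q$. This is harmless under $\Hyp_d$, because $k$ is chosen last. Applying the construction recursively gives Theorem~\ref{thm:hyper}.

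We also determine how far this approach can go for graphs. Theorem~\ref{thm:limit} shows that, for large $q$, every code with this pairwise property has shares of relative length $\Omega_d(r^{-1/(2d)})$. So no better code can raise the power of $r$ in Theorem~\ref{thm:graph}.

\paragraph{Previous Works.}
The closest work is the note~\cite{Note26}, which proves total FPT-inapproximability of $\Clique$ assuming that $k$-Clique has no $n^{o(k)}$-time algorithm. The qualitative part of Theorem~\ref{thm:graph} for $d=2$ is thus due to that note. Our comparison is with its stated theorem, and we claim no priority for ingredients that the two proofs may share. What we add is the explicit exponent with its matching coding bound, the weaker hypotheses, and the nearly linear exponent for hypergraphs.

Under $\mathsf{FPT}\ne\mathsf{W}[1]$, Lin~\cite{Lin21} excluded constant ratios for $\Clique$, and Karthik and Khot~\cite{KK22} excluded ratios $k^{o(1)}$. For recent work on polynomial ratios, see~\cite{SR26}. Table~\ref{tab} compares worst-case results that apply to every non-trivial ratio.

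\begin{table}[h]
\centering
\begin{tabular}{c|c|c|c}
\bf Input & \bf Time Lower Bound & \bf Assumption & \bf Reference\\ \hline
graphs & $N^{\Omega(r)}$ & Gap-ETH (refuted) & \cite{CCK17}\\
graphs & not FPT & Clique Hypothesis & \cite{Note26}\\
graphs & $N^{\Omega(r^{1/4})}$ & Clique Hypothesis & Theorem~\ref{thm:graph}\\
graphs & $N^{\Omega(r^{1/(2d)})}$ & $\Hyp_d$, any $d$ & Theorem~\ref{thm:graph}\\
$(2j-1)$-uniform & $N^{\Omega(r^{1-1/j})}$ & Clique Hypothesis & Theorem~\ref{thm:hyper}\\ \hline
\end{tabular}
\caption{Lower bounds for the $(q,r)$-gap problem with $q$ arbitrarily larger than $r$.}\label{tab}
\end{table}

\paragraph{Other Related Works.}
Several ideas in our proofs come from elsewhere. Sending a sum of which the receiver has stored all terms but one is the principle of coded caching, due to Maddah-Ali and Niesen~\cite{MN14}. Indexing the pieces of a long message by all possible tables, so that rows can be permuted freely, is inspired by the amortized secret sharing of Applebaum and Arkis~\cite{AA18}. Our graph is in the style of Feige et al.~\cite{FGLSS96} and Lin~\cite{Lin21}, and its consistency test is the usual comparison of rows and columns in a product code. Lin, Ren, Sun and Wang~\cite{LRSW23} developed a general route from locally decodable codes to gaps for $\Clique$. Our coding bound combines Ramsey's theorem with a counting argument in the spirit of Katz and Trevisan~\cite{KT00}. For $\DomSet$, total FPT-inapproximability is known under $\mathsf{FPT}\ne\mathsf{W}[1]$~\cite{KLM19,Lin19}.

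\paragraph{Organization.}
Section~\ref{sec:prelim} contains the definitions and hypotheses. Section~\ref{sec:codes} constructs the code and proves its optimality. Section~\ref{sec:hard} derives the hardness results, and Section~\ref{sec:concl} lists what remains open.

\section{Preliminaries}\label{sec:prelim}

A \emph{clique} of an $h$-uniform hypergraph $G$ is a set of vertices all of whose $h$-element subsets are edges. We write $\Clique(G)$ for the largest size of a clique. Graphs are the case $h=2$. For a graph $G$, $\DomSet(G)$ is the smallest size of a dominating set. We write $\one_B$ for the indicator vector of a set $B$. Subscripts on $O(\cdot)$ list quantities on which the hidden factor may depend.

\subsection{FPT Approximation}

For $q\ge r$, the \emph{$(q,r)$-gap problem} is to distinguish $\Clique(G)\ge q$ from $\Clique(G)<r$. Following~\cite{CCK17}, $\Clique$ is \emph{totally FPT inapproximable} if, for every computable ratio $\alpha(q)=o(q)$, no algorithm distinguishes $\Clique(G)\ge q$ from $\Clique(G)<q/\alpha(q)$ in time $f(q)N^{O(1)}$ with $f$ computable. Such an algorithm would solve the $(q(r),r)$-gap problem in time $O_r(N^{O(1)})$ for a computable function $q(r)$, namely one with $q(r)/\alpha(q(r))\ge r$. So the time bound in Theorem~\ref{thm:graph} implies total FPT-inapproximability.

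\subsection{The Hypotheses}

An instance of \emph{$d$-CSP} has variables $x_1,\dots,x_k$ over the alphabet $[n]$. For some non-empty sets $I\subseteq[k]$ with $|I|\le d$, it lists a constraint $R_I\subseteq[n]^I$ with \emph{scope} $I$. It is \emph{satisfiable} if some $x\in[n]^k$ has $x|_I\in R_I$ for all these $I$.

\begin{hypothesis}[$\Hyp_d$]
There is $\varepsilon>0$ such that, for infinitely many $k$, satisfiability of $d$-CSP with $k$ variables cannot be decided in time $O_k(n^{\varepsilon k})$.
\end{hypothesis}

Finding a $k$-clique in a $d$-uniform hypergraph is a $d$-CSP with $k$ variables. Conversely, for $k\ge d$, such a CSP is a $k$-clique problem on the vertex set $[k]\times[n]$. So this is the hypothesis described in the introduction. The much stronger conjecture that hypercliques need time $n^{k-o(1)}$ is false~\cite{Fis26,CIMY26}, but no $n^{o(k)}$-time algorithm is known even for $d=2$ (see~\cite{Note26}).

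Like the lower bounds of~\cite{CCK17}, our statements allow a separate algorithm for each value of the parameters. Proposition~\ref{prop:uniform} gives the version for a single algorithm. All our reductions are deterministic, so the randomized forms of the hypotheses give the same bounds for randomized algorithms.

\section{Codes with Recovery from Few Shares}\label{sec:codes}

\subsection{Definitions and Results}

Let $\cF_1,\dots,\cF_q$ be families of subsets of $[k]$. Given elements $x_1,\dots,x_k$ of an abelian group, the $a$-th \emph{share} is the list of sums $\sum_{i\in B}x_i$ for $B\in\cF_a$. We say that $A\subseteq[q]$ \emph{recovers} $i$ if $\one_{\{i\}}$ is an integer combination of the vectors $\one_B$ with $B\in\bigcup_{a\in A}\cF_a$. The same combination of the stored sums then equals $x_i$. Every superset of $A$ also recovers $i$.

\begin{theorem}[Construction]\label{thm:code}
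For all integers $j,t\ge2$ and $q\ge1$ there is a computable number $k_0=k_0(j,t,q)$ with the following property. For every $k\ge k_0$ one can compute families $\cF_1,\dots,\cF_q$ of subsets of $[k]$ and colorings $\chi_1,\dots,\chi_k:[q]\to\Z_{t^j}$ such that:
\begin{itemize}
\item (Size) $|\cF_a|\le 2jk/t^{j-1}$ for every $a\in[q]$.
\item (Recovery) If $A\subseteq[q]$ has $j$ elements and $\chi_i$ is constant on $A$, then $A$ recovers $i$.
\end{itemize}
\end{theorem}

Note that $q$ affects only $k_0$. The property that we need for graphs can be stated without reference to linearity.

\begin{definition}
Let $\Sigma$ be a finite set with $|\Sigma|\ge2$. Let $E_1,\dots,E_q$ be functions on $\Sigma^k$, each taking at most $|\Sigma|^{\eta k}$ values. For $a\ne b$, let $D_{ab}$ be the set of $i\in[k]$ such that $x_i$ is a function of $(E_a(x),E_b(x))$. The functions form a \emph{$(q,r,d)$-pair code of rate $\eta$} if, for every $r$-element set $A\subseteq[q]$ and every $I\subseteq[k]$ with $|I|\le d$, there are distinct $a,b\in A$ with $I\subseteq D_{ab}$.
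\end{definition}

With $j=2$, Theorem~\ref{thm:code} gives $(q,t^{2d}+1,d)$-pair codes of rate $4/t$ for every $q$, because two of any $t^{2d}+1$ indices agree under $d$ given colorings. So the rate $O(r^{-1/(2d)})$ is achievable. The next theorem shows that it is optimal. It is not used in the hardness proofs.

\begin{theorem}[Optimality]\label{thm:limit}
For every $d\ge1$ there is $c_d>0$ such that the following holds for every $r\ge2$ and every $(q,r,d)$-pair code of rate $\eta$ on $\Sigma^k$.
\begin{enumerate}
\item If $q$ exceeds a threshold that depends only on $r$ and $d$, then $\eta\ge c_d\,r^{-1/(2d)}$.
\item If $\eta<1/2$, then $q$ is less than the $k$-color Ramsey number of the complete graph $K_r$.
\end{enumerate}
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:code}}

\begin{proof}
We first work on a special ground set $\Omega$, whose elements are tables. Put $L=t^j$. The columns of a table are indexed by $[q]$, and its rows are divided into levels $1,\dots,j$. For $l<j$ there are $t^l$ rows of level $l$, and there is a single row $\rho^*$ of level $j$. Let $m_l$ be the number of rows of level $l-1$. Thus $m_1=0$, and $m_l=t^{l-1}$ for $2\le l\le j$.

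An element $\omega\in\Omega$ consists of arbitrary entries $\omega[\rho,a]\in\Z_L$, one for each row $\rho$ and column $a$, and an arbitrary \emph{counter} in $\Z_{m_l+1}$ for each level $l$. Its coloring is the top row:
\[
\chi_\omega(a)=\omega[\rho^*,a].
\]

A \emph{tag of level $l<j$} is a pair $(\rho,0)$, where $\rho$ is a row of level $l$. A \emph{tag of level $j$} is a pair $(\rho^*,v)$ with $v\in\Z_L$. There are exactly $t^l$ tags of level $l$, for every $l\in[j]$.

Fix $a\in[q]$ and a tag $\tau=(\rho,v)$ of level $l$. Write $m=m_l$, and let $\rho_1,\dots,\rho_m$ be the rows of level $l-1$. We define a map $\pi_{a,\tau}:\Omega\to\Omega$. It adds one to the counter of level $l$. In every column $b\ne a$, it rewrites the entries in rows $\rho,\rho_1,\dots,\rho_m$ so that the tuple
\begin{equation}\label{eq:tuple}
(w_0,w_1,\dots,w_m)=\bigl(\omega[\rho,b]-v,\ \omega[\rho_1,b],\ \dots,\ \omega[\rho_m,b]\bigr)
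\end{equation}
becomes $(w_m,w_0,\dots,w_{m-1})$. It changes nothing else.

Applying $\pi_{a,\tau}$ exactly $m+1$ times gives the identity. Because of the counter, every orbit has exactly $m+1$ elements. Since column $a$ is untouched, the set
\[
\Omega_{a,\tau}=\{\omega\in\Omega:\omega[\rho,a]=v\}
\]
is a union of orbits. Let $\cF_a$ consist of the orbits of $\pi_{a,\tau}$ inside $\Omega_{a,\tau}$, for all tags $\tau$. For $j=2$, the orbits of level $1$ are singletons and those of level $2$ partition $\Omega$ into blocks of size $t+1$, as in the introduction.

\paragraph{Size.}
We have $|\Omega_{a,\tau}|=|\Omega|/L$ and $m_l+1\ge t^{l-1}$. Therefore
\[
|\cF_a|\le\sum_{l=1}^{j}t^l\cdot\frac{|\Omega|}{L(m_l+1)}\le\frac{j|\Omega|}{t^{j-1}}.
\]

\paragraph{Recovery.}
We prove the following by induction on $l$. If $\tau=(\rho,v)$ is a tag of level $l$, if $|A|=l$, and if $\omega[\rho,b]=v$ for all $b\in A$, then $A$ recovers $\omega$. The case $l=j$ is the required statement.

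Choose any $a\in A$. Then $\omega\in\Omega_{a,\tau}$, so the orbit $B$ of $\omega$ under $\pi=\pi_{a,\tau}$ belongs to $\cF_a$. If $l=1$, then $B=\{\omega\}$ and we are done. Let $l\ge2$. In every column $b\in A\setminus\{a\}$, the tuple \eqref{eq:tuple} has $w_0=0$. For $1\le u\le m_l$, applying $\pi$ exactly $u$ times moves this zero to position $u$. Hence $\omega_u=\pi^u(\omega)$ satisfies
\[
\omega_u[\rho_u,b]=0\qquad\text{for all }b\in A\setminus\{a\}.
\]
Since $(\rho_u,0)$ is a tag of level $l-1$, the induction hypothesis shows that $A\setminus\{a\}$ recovers $\omega_u$. The identity $\one_{\{\omega\}}=\one_B-\sum_{u=1}^{m_l}\one_{\{\omega_u\}}$ completes the induction.

\paragraph{Arbitrary $k$.}
Let $k_0=|\Omega|$ and $k\ge k_0$. Take $\lceil k/k_0\rceil\le 2k/k_0$ disjoint copies of the construction. Identify $[k]$ with a subset of their union, and intersect every set of every family with $[k]$. Linear identities between indicator vectors survive this restriction, and each family has at most $2jk/t^{j-1}$ members.
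\end{proof}

\subsection{Proof of Theorem~\ref{thm:limit}}

\begin{proof}
For $S\subseteq[q]$, let $D_S$ be the union of the sets $D_{ab}$ over all pairs in $S$. The values $E_a(x)$ with $a\in S$ determine $x|_{D_S}$. Counting values gives
\begin{equation}\label{eq:count}
|D_S|\le|S|\,\eta k.
\end{equation}

For the second statement, \eqref{eq:count} lets us color each pair $\{a,b\}$ by some $i\in[k]\setminus D_{ab}$. A monochromatic $K_r$ of color $i$ would violate the definition with $I=\{i\}$.

For the first statement, suppose that $\eta<c_dr^{-1/(2d)}$ for a sufficiently small $c_d$. We will find $I$ and $A$ that violate the definition. Let $M=2^m$ satisfy $2r\le M<4r$, and put $s_l=\lceil 2\cdot2^{l/(2d)}\rceil$ for $l\in[m]$.

\paragraph{Selecting the indices.}
Call $i$ \emph{private} to a pair $\{a,b\}$ in $S$ if this is the only pair in $S$ with $i\in D_{ab}$. Different pairs have disjoint sets of private coordinates. By \eqref{eq:count}, every set $S$ of size $s\ge2$ therefore has a pair with at most $s\eta k/\binom s2\le4\eta k/s$ private coordinates. Fix one such pair, and call it the \emph{light pair} of $S$. Color $S$ by the positions of the two members of its light pair in the increasing order of $S$.

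Apply Ramsey's theorem to the subsets of sizes $s_1,\dots,s_m$ in turn. If $q$ is large in terms of $r$ and $d$, we get $W\subseteq[q]$ of size $(M+1)(s_m+1)$ such that, for each $l$, all $s_l$-element subsets of $W$ have the same color. Choose $a_1<\dots<a_M$ in $W$ so that each of the $M+1$ gaps they leave contains at least $s_m$ elements of $W$.

Halving the sequence $a_1,\dots,a_M$ repeatedly gives its dyadic intervals. Let $J$ be one of length $2^l\ge2$, with halves $J'$ and $J''$. Choose a set $T_J$ of $s_l-2$ elements of $W$ from three gaps: the one before $J$, the one between $J'$ and $J''$, and the one after $J$. Take from each gap the number of elements dictated by the common color. Then, for all $a\in J'$ and $b\in J''$, the light pair of $T_J\cup\{a,b\}$ is $\{a,b\}$.

\paragraph{Deleting indices.}
Draw $i_1,\dots,i_d\in[k]$ uniformly and independently, and let $I=\{i_1,\dots,i_d\}$. First delete each $a\in\{a_1,\dots,a_M\}$ for which $I$ meets $D_{T_J\cup\{a\}}$ for some dyadic interval $J\ni a$ of length at least two. By \eqref{eq:count}, the expected number of deletions is at most
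\[
M\cdot d\eta\sum_{l=1}^m s_l=M\cdot O_d\bigl(\eta M^{1/(2d)}\bigr)\le M/4.
\]

Call a pair $\{a,b\}$ \emph{bad} if both members survive and $I\subseteq D_{ab}$. Let $J$ be the smallest dyadic interval containing $a$ and $b$, and let $|J|=2^l$. Every other pair in $T_J\cup\{a,b\}$ lies in $T_J\cup\{a\}$ or in $T_J\cup\{b\}$. So if $\{a,b\}$ is bad, then all of $i_1,\dots,i_d$ are private to it in $T_J\cup\{a,b\}$. This has probability at most $(4\eta/s_l)^d\le(2\eta)^d2^{-l/2}$. There are $M2^{l-2}$ pairs with $|J|=2^l$, so the expected number of bad pairs is at most
\[
M(2\eta)^d\sum_{l=1}^m2^{l/2-2}\le M(2\eta)^d\sqrt M\le M/4.
\]
Delete one member of each bad pair. For some outcome $I$, at least $M/2\ge r$ indices remain, and no two of them satisfy $I\subseteq D_{ab}$. This is a contradiction.
\end{proof}

\section{Hardness for Combinatorial Problems}\label{sec:hard}

\subsection{Maximum Clique in Graphs and Hypergraphs}

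We prove Theorems~\ref{thm:graph} and~\ref{thm:hyper} together. The scope of each constraint will be split into $g$ groups of at most $e$ variables, and each group will be recovered by $j$ shares. Throughout this subsection, fix integers $d,j\ge2$ and $e,g\ge1$ with $d\le eg$, and put
\[
h=g(j-1)+1,\qquad \theta=\frac{j-1}{je}.
\]
Theorem~\ref{thm:graph} corresponds to $(j,g,e)=(2,1,d)$, for which $h=2$ and $\theta=1/(2d)$. Theorem~\ref{thm:hyper} corresponds to $(g,e)=(d,1)$, for which $h=d(j-1)+1$ and $\theta=1-1/j$.

\begin{theorem}\label{thm:reduction}
There is a deterministic reduction that takes integers $t,q\ge2$ and a $d$-CSP instance $\Gamma$ with $k\ge k_0(j,t,q)$ variables over $[n]$, and produces an $h$-uniform hypergraph $G$ with the following properties, where $T=t^{j-1}$.
\begin{itemize}
\item (Size) $G$ has at most $N_0=q\,(4q)^{(2j+1)k}\,n^{(2j+1)k/T}$ vertices, and it is built in time $O_{k,q,t}(N_0^h\,n^{O(d)})$. The hidden factor is computable.
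\item (Completeness) If $\Gamma$ is satisfiable, then $\Clique(G)\ge q$.
\item (Soundness) If $\Gamma$ is unsatisfiable, then $\Clique(G)<h\,t^{je}$.
\end{itemize}
\end{theorem}

\begin{proof}
Let $P=\max\{q,\lceil n^{1/T}\rceil\}$, and choose a prime $p$ with $P\le p\le2P$. Then $p\le4qn^{1/T}$, and we may regard $1,\dots,q$ as distinct elements of $\F_p$. Let $\Sigma$ be the space of polynomials over $\F_p$ of degree less than $T$. Since $|\Sigma|\ge n$, we may identify $[n]$ with a subset of $\Sigma$. Letting the variables range over all of $\Sigma$, with the same relations $R_I$, does not affect satisfiability.

Take the families $\cF_a$ and the colorings $\chi_i$ from Theorem~\ref{thm:code}. Whenever a set $A\subseteq[q]$ recovers a variable $i$, fix integers $\lambda^{A,i}_{a,B}$ with
\[
\one_{\{i\}}=\sum_{a\in A}\sum_{B\in\cF_a}\lambda^{A,i}_{a,B}\,\one_B.
\]
Finding them is a finite computation that does not depend on $n$.

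The vertices of $G$ are all triples $(a,z,y)$ with
\[
a\in[q],\qquad z:\cF_a\to\Sigma,\qquad y:[k]\to\F_p.
\]
We call $a$ the \emph{index} of the vertex. The intended meaning is that $z$ is the $a$-th share of an assignment $x\in\Sigma^k$, and that $y(i)$ is the value of the polynomial $x_i$ at the point $a$.

Consider $h$ vertices with distinct indices, written $(a,z_a,y_a)$ for $a\in A$. They form an edge if they pass both of the following tests. There are no other edges.
\begin{itemize}
\item \emph{Consistency test.} For all distinct $a,b\in A$ and all $B\in\cF_a$, the polynomial $z_a(B)$ takes the value $\sum_{i\in B}y_b(i)$ at the point $b$.
\item \emph{Constraint test.} For every constraint $R_I$ such that $A$ recovers all $i\in I$, the \emph{decoded values}
\[
\hat x_i=\sum_{a\in A}\sum_{B\in\cF_a}\lambda^{A,i}_{a,B}\,z_a(B)
\]
satisfy $(\hat x_i)_{i\in I}\in R_I$.
\end{itemize}

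Say that a vertex $(a,z,y)$ \emph{agrees with} $x\in\Sigma^k$ if $z(B)=\sum_{i\in B}x_i$ for all $B\in\cF_a$. If all $h$ vertices agree with $x$, then every decoded value $\hat x_i$ equals $x_i$.

\paragraph{Size.}
The function $z$ consists of $T|\cF_a|\le2jk$ field elements, and $y$ consists of $k$ more. So there are at most $qp^{(2j+1)k}\le N_0$ vertices. Each set of $h$ vertices can be tested in time $O_{k,q,t}(n^{O(d)})$.

\paragraph{Completeness.}
Let $x$ satisfy $\Gamma$. For each $a\in[q]$, take the vertex of index $a$ that agrees with $x$ and has $y(i)=x_i(a)$ for all $i$. Any $h$ of these vertices pass the consistency test, because evaluation is linear. They pass the constraint test, because their decoded values are those of $x$. So these $q$ vertices form a clique.

\paragraph{Soundness.}
Let $C$ be a clique of size $ht^{je}$. We show that $\Gamma$ is satisfiable. Any two vertices of $C$ lie in a common edge, so they have distinct indices and satisfy the equations of the consistency test. Split $C$ into a set $C_0$ of $T$ vertices and the remainder $C_1$. Since $T<t^{je}$, we have
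\begin{equation}\label{eq:C1}
|C_1|>(h-1)t^{je},
\end{equation}
and in particular $|C_1|\ge h$.

For each $i\in[k]$, let $x_i\in\Sigma$ be the unique polynomial with $x_i(b)=y'(i)$ for all $(b,z',y')\in C_0$. Let $(a,z,y)\in C_1$ and $B\in\cF_a$. By the consistency test, the polynomials $z(B)$ and $\sum_{i\in B}x_i$ coincide at the $T$ indices of $C_0$. Both have degree less than $T$, so they are equal. Hence every vertex of $C_1$ agrees with $x$.

Now take any constraint $R_I$. Write $I=I_1\cup\dots\cup I_g$ with $|I_s|\le e$ for each $s$, allowing empty groups. For each $s$, partition $C_1$ according to the tuple $(\chi_i(a))_{i\in I_s}$, where $a$ is the index of the vertex. This partition has at most $t^{je}$ classes, so at most $(j-1)t^{je}$ vertices lie in classes of size less than $j$. Over all $g$ partitions, this accounts for at most $(h-1)t^{je}$ vertices. By \eqref{eq:C1}, some $u\in C_1$ lies in a class of size at least $j$ in every partition.

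Take $u$ together with $j-1$ further members of each of its $g$ classes. These are at most $h$ vertices, and we extend them to exactly $h$ vertices of $C_1$. By Theorem~\ref{thm:code}, their indices recover every $i\in I$. They form an edge and all agree with $x$, so the constraint test gives $x|_I\in R_I$. Since the constraint was arbitrary, $x$ satisfies $\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:graph} and~\ref{thm:hyper}]
Let $\varepsilon$ be the constant in $\Hyp_d$. Put
\[
c=2^{1-j}h^{-\theta},\qquad \delta=\frac{\varepsilon c}{2(2j+1)},
\]
and choose $r_0\ge h2^{je}$ with $\delta r_0^\theta\ge h$. Suppose that, for some $q\ge r\ge r_0$, an algorithm solves the $(q,r)$-gap problem on $h$-uniform hypergraphs in time $O_{q,r}(N^{\delta r^\theta})$.

Let $t=\lfloor(r/h)^{1/(je)}\rfloor$. Then $t\ge2$, $ht^{je}\le r$ and $T=t^{j-1}\ge cr^\theta$. For every $k\ge k_0(j,t,q)$, we decide $d$-CSP with $k$ variables by applying Theorem~\ref{thm:reduction} and running the algorithm on $G$. Since $h\le\delta r^\theta$, the exponent of $n$ in the total running time is at most
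\[
\frac{(2j+1)k}{T}\cdot\delta r^\theta+O(d)\le\frac{\varepsilon k}{2}+O(d).
\]
This is at most $\varepsilon k$ for all large $k$, which contradicts $\Hyp_d$.
\end{proof}

The same reduction turns a single approximation algorithm into a single exact algorithm.

\begin{proposition}\label{prop:uniform}
Let $q(r)\ge r$ and $f(r)$ be computable functions, and let $\beta(r)=o(r^\theta)$. Suppose that one algorithm, given $r$ and an $h$-uniform hypergraph on $N$ vertices, solves the $(q(r),r)$-gap problem in time $f(r)N^{\beta(r)}$. Then one algorithm decides $d$-CSP in time $f'(k)n^{o(k)}$ for a computable $f'$. In particular, a non-trivial FPT-approximation for $\Clique$ in graphs gives such an algorithm for every $d$.
\end{proposition}

\begin{proof}
Write $r_t=ht^{je}$. Given an instance with $k$ variables, compute the largest $t\in\{2,\dots,k\}$ with $k_0(j,t,q(r_t))\le k$. Use brute force if there is none. Every fixed $t$ qualifies once $k$ is large, so $t\to\infty$ as $k\to\infty$. Apply Theorem~\ref{thm:reduction} with $t$ and $q(r_t)$, and run the algorithm with $r=r_t$. The exponent of $n$ is at most $(2j+1)k\,(\beta(r_t)+h)/t^{j-1}+O(d)$. This is $o(k)$, because $r_t^\theta=h^\theta t^{j-1}$.
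\end{proof}

\subsection{Set Cover and Dominating Set}

For $\DomSet$, the conclusion of~\cite{CCK17} can be recovered in full, and no code is needed. The proof is a simple variation on known ideas: we group the variables as in~\cite{PW10}, and then create a gap by exploiting a comparatively small universe, as in~\cite{Lin19}.

\begin{theorem}\label{thm:domset}
Assume $\Hyp_d$ for some $d\ge2$. There are $\delta,q_0>0$ such that, for all integers $r\ge q\ge q_0$, distinguishing $\DomSet(G)\le q$ from $\DomSet(G)>r$ on $N$-vertex graphs is impossible in time $O_{q,r}(N^{\delta q})$.
\end{theorem}

\begin{proof}
Let $\Gamma$ be a $d$-CSP instance with $k\ge qdr^{q+1}$ variables. Partition $[k]$ into non-empty sets $V_1,\dots,V_q$ of size at most $2k/q$. We first build a Set Cover instance.

An element of the universe is a tuple $(U,\Lambda_1,\dots,\Lambda_q)$, where $U\subseteq[k]$ has size at most $dr^q$ and each $\Lambda_a\subseteq[n]^{U\cap V_a}$ has size at most $r$. We require that every assignment in $\Lambda_1\times\dots\times\Lambda_q$ violates a constraint whose scope lies in $U$. This is vacuous if some $\Lambda_a$ is empty. For each $a\in[q]$ and $\alpha\in[n]^{V_a}$ there is a set $S_{a,\alpha}$, which contains the tuples with $\alpha|_{U\cap V_a}\notin\Lambda_a$.

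\paragraph{Completeness.}
If $x$ satisfies $\Gamma$, then $x|_U\notin\Lambda_1\times\dots\times\Lambda_q$ for every element of the universe. So the $q$ sets $S_{a,x|_{V_a}}$ form a cover.

\paragraph{Soundness.}
Suppose that $\Gamma$ is unsatisfiable, and choose at most $r$ sets. Let $L_a$ consist of those $\alpha$ for which $S_{a,\alpha}$ is chosen. Each of the at most $r^q$ assignments in $L_1\times\dots\times L_q$ violates a constraint. Pick one violated constraint for each, and let $U$ be the union of their scopes. Let $\Lambda_a$ consist of the restrictions of the members of $L_a$ to $U\cap V_a$. Then $(U,\Lambda_1,\dots,\Lambda_q)$ is an element of the universe, and no chosen set contains it.

\paragraph{Running Time Lower Bound.}
If some element lies in no set, we reject $\Gamma$. Otherwise, form a graph on the sets and the elements by joining all sets to one another and each set to its elements. In a dominating set, an element can be replaced by a set containing it, so the domination number equals the size of a smallest cover.

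There are $O_k(n^{2k/q})$ sets and $O_k(n^{dr^{q+1}})\le O_k(n^{k/q})$ elements. The graph is built in time $O_k(n^{4k/q+O(d)})$. With $\delta=\varepsilon/4$ and $q_0=8/\varepsilon$, an algorithm as in the statement would decide $\Gamma$ in time $O_k(n^{\varepsilon k/2+O(d)})$ for all large $k$. This contradicts $\Hyp_d$.
\end{proof}

\subsection{Maximum Induced Subgraph with Hereditary Properties}

The Ramsey argument of~\cite{CCK17} carries our bound over to hereditary properties. Let $A_\Pi(G)$ be the largest number of vertices in an induced subgraph of $G$ with property $\Pi$.

\begin{corollary}
Assume $\Hyp_d$. Let $\Pi$ be a hereditary property that contains all edgeless graphs but not $K_s$. Then, for all large $r$ and all $q\ge r$, distinguishing $A_\Pi(G)\ge q$ from $A_\Pi(G)<r$ needs time $N^{\Omega(r^{1/(2d(s-1))})}$. The same holds with the roles of complete and edgeless graphs exchanged.
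\end{corollary}

\begin{proof}
Let $r'=\lfloor r^{1/(s-1)}\rfloor$, and let $\bar G$ be the complement of $G$. If $\Clique(G)\ge q$, then $A_\Pi(\bar G)\ge q$. If $\Clique(G)<r'$, then an induced subgraph of $\bar G$ with property $\Pi$ has no $K_s$ and no independent set of size $r'$. By Ramsey's theorem it has fewer than $\binom{r'+s-2}{s-1}\le(r')^{s-1}\le r$ vertices. Now apply Theorem~\ref{thm:graph} to $(q,r')$. For the other case, omit the complementation.
\end{proof}

\section{Conclusion and Discussions}\label{sec:concl}

We have shown that, under the Clique Hypothesis, the promise of an arbitrarily large constant-size clique does not bring the cost of finding an $r$-clique below $N^{\Omega(r^{1/4})}$. Two stronger statements remain open.

The first is that the Clique Hypothesis makes $\Clique$ inherently enumerative in graphs, with exponent $\Omega(r)$. We come close to this only for hypergraphs. By the first part of Theorem~\ref{thm:limit}, a reduction that tests constraints by decoding their variables from a pair code cannot get past $r^{1/4}$.

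The second is total FPT-inapproximability under $\mathsf{FPT}\ne\mathsf{W}[1]$. An FPT reduction of our type would need shares of $\eta k=O(1)$ symbols. Applying \eqref{eq:count} to $r$ shares then gives $k=O(r)$. So, once $k$ is large, the second part of Theorem~\ref{thm:limit} bounds $q$ by a fixed function of $r$.

These limitations concern pair codes only. They suggest looking for a way to verify an arbitrary constraint without any pair of vertices learning the values of its variables. We also leave open whether the results of~\cite{CCK17} on Maximum Balanced Biclique and Densest $k$-Subgraph follow from the Clique Hypothesis.

\end{document}
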